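\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{mathtools}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\theoremstyle{remark}
\newtheorem{REM}[THM]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\II}{\mathbb{I}}
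\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\Split}{\operatorname{Split}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\Fraisse}{Fra\"\i{}ss\'e}

\title[Undecidability of tractability and definability]{Undecidability of tractability and definability over a finitely bounded homogeneous structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely bounded homogeneous structure $\bG$ for which the border drawn by the Bodirsky--Pinsker conjecture is undecidable. No algorithm separates the first-order reducts of $\bG$ whose constraint satisfaction problem is solved by Gaussian elimination from those that primitively positively construct $K_3$. Primitive positive, existential positive, existential and first-order definability in reducts of $\bG$ are undecidable as well. Thus the Ramsey hypothesis cannot be removed from the decidability theorem of Bodirsky, Pinsker and Tsankov.

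The construction starts from ultrametric spaces whose balls carry trees labelled by distances. As in the theory of echeloned spaces, we retain only the order of the numbers involved, and this yields a \Fraisse\ class in a finite signature. A parity property of medians in trees then allows us to simulate a counter machine by a definable system of linear equations over the two-element field.
\end{abstract}

\maketitle

The constraint satisfaction problem $\CSP(\bB)$ of a relational structure $\bB$ asks whether a given finite structure maps homomorphically to $\bB$. For finite $\bB$ its complexity was determined by Bulatov and Zhuk (see \cite{Bul17,Zhu20}). The problem is NP-complete if $\bB$ primitively positively constructs the triangle $K_3$, and it is in P otherwise. This classification is effective, because the second case occurs exactly when $\bB$ has a Siggers polymorphism (see \cite{Sig10,BOP18}).

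Bodirsky and Pinsker conjectured that the same dichotomy holds for all first-order reducts of finitely bounded homogeneous structures (see \cite{BPP21}, and \cite{BOP18,BKOPP19} for the formulation used here). Such a reduct is described by finitely many formulas. It is therefore natural to ask whether the conjectured classification is effective, too: can one compute from the description on which side of the border the reduct lies?

A closely related question concerns definability. Fix a finitely bounded homogeneous structure. Given quantifier-free formulas defining relations $R_0,\dots,R_k$ in it, can one decide whether $R_0$ is definable from $R_1,\dots,R_k$? Bodirsky, Pinsker and Tsankov \cite{BPT13} gave a positive answer for primitive positive, existential positive and existential definitions, provided that the structure is definable in a finitely bounded ordered homogeneous structure with the Ramsey property. They showed that finite boundedness is needed. They left open whether the Ramsey hypothesis is a real restriction, and also the case of first-order definitions.

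Further positive results are known for interpretability (see \cite{FP26}), for containment in guarded monotone SNP (see \cite{BPR23}), and for constraint systems and linear equations that are definable over a pure set (see \cite{KKOT15,GHL22}). In the other direction, Rydval \cite{Ryd} proved that comparing reducts of two finitely bounded amalgamation classes is 2NEXPTIME-hard. He also proved that several properties of Datalog sentences are undecidable, but there the input need not describe an $\omega$-categorical structure.

In this paper we answer both questions in the negative, for one fixed finitely bounded homogeneous structure. The main tool comes from the \emph{echeloned spaces} of Gheysens, Pavlica, Pech, Pech and Schneider \cite{Ech23}. They replace a metric by the order of its values. Infinitely many distances then fit into a finite signature, and two spaces can be amalgamated by first aligning their chains of values. We apply this idea to spaces in which distances also occur as labels, so that one part of a space can point to a larger ball around it. In every finite space these pointers can be organized into a counter. The signature itself only compares numbers and cannot count.

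Some other ingredients have precedents as well. Ultrametric spaces with a variable chain of distances are studied in \cite{BKKM26}. Attaching a tree to every node of another tree is reminiscent of the construction in \cite{BM06}. Cocycles built from the median of three points in a tree are familiar from bounded cohomology (see \cite{MS04}), and turning solutions of linear equations into automorphisms is standard in the theory of finite covers (see \cite{EMI97}).

In Section~\ref{sec_spaces} we introduce decorated spaces. Section~\ref{sec_Fraisse} shows that their echelons are the finite substructures of a finitely bounded homogeneous structure $\bM$ (see Theorem~\ref{thm_M}).

In Section~\ref{sec_heights} we construct the counter (see Proposition~\ref{prop_height}). It is used in Section~\ref{sec_linear} to show that solvability of linear systems definable over $\bM$ is undecidable (see Theorem~\ref{thm_linear}).

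Section~\ref{sec_main} contains the main results: the undecidability of the tractability border (see Theorem~\ref{thm_csp}) and of definability (see Theorem~\ref{thm_def}).

Our terminology follows \cite{Hod93,Bod21}. All structures have finite relational signatures. A structure is \emph{finitely bounded} if there is an $m$ such that a finite structure embeds into it whenever all its substructures with at most $m$ elements do. A \emph{reduct} of a homogeneous structure has the same domain and finitely many relations, each given by a quantifier-free formula. We abbreviate ``primitive positive'' to ``pp''. A structure $\bB$ \emph{pp-constructs} $K_3$ if, for some $k$, a pp-formula with $2k$ free variables defines a directed graph on $B^k$ that is homomorphically equivalent to $K_3$. In this case $\CSP(\bB)$ is NP-hard (see \cite{BOP18}). The CSP of a reduct of a finitely bounded homogeneous structure is always in NP (see \cite{Bod21}).

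\section{Decorated spaces}\label{sec_spaces}

By a \emph{tree} we mean a finite connected acyclic graph with at least two vertices and without vertices of degree $2$. Vertices that are not leaves are called \emph{inner}. Trees are identified if they are isomorphic over their leaves.

Three distinct leaves $a,b,c$ have a \emph{median} $\med(a,b,c)$, the inner vertex that lies on all three paths between them. For a set $Y$ of at least two leaves of $T$, the \emph{restriction} $T|Y$ is obtained from the smallest connected subgraph containing $Y$ by suppressing the vertices of degree $2$. Its inner vertices are exactly the medians of triples from $Y$.

\begin{LEM}\label{lem_parity}
Let $o,a,b,c$ be distinct leaves of a tree. Then every vertex occurs an even number of times in the list
\[
\med(o,a,b),\quad \med(o,b,c),\quad \med(o,c,a),\quad \med(a,b,c).
\]
\end{LEM}

\begin{proof}
The restriction to $\{o,a,b,c\}$ has either one inner vertex, which occurs four times, or two inner vertices, each of which occurs twice.
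\end{proof}

The next lemma is a weak form of a well-known fact (cf.~\cite{BD86}).

\begin{LEM}\label{lem_glue}
A tree is determined by its restrictions to sets of at most four leaves. Moreover, let $L$ be a finite set with $|L|\geq 2$. Suppose that for every $Y\subseteq L$ with $2\leq |Y|\leq 8$ we are given a tree $T_Y$ with leaf set $Y$, and that these trees are compatible with restriction. Then there is a tree $T$ with leaf set $L$ such that $T|Y=T_Y$ whenever $2\leq|Y|\leq 7$.
\end{LEM}

\begin{proof}
Let $T$ be a tree and fix a leaf $o$. For leaves $a,b\neq o$ consider the vertex at which the paths from $a$ and $b$ to $o$ first meet. Let $C_T(a,b)$ be the set of leaves $c\neq o$ whose path to $o$ contains this vertex. Then $T$ is the Hasse diagram of the sets $C_T(a,b)$ under inclusion, with $o$ attached to the largest set. Whether $c\in C_T(a,b)$ depends only on $T|\{o,a,b,c\}$. This proves the first assertion.

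For the second, fix $o\in L$ and define $C(a,b)\subseteq L\setminus\{o\}$ by the same rule, using the trees $T_{\{o,a,b,c\}}$. Clearly $a,b\in C(a,b)$ and $C(a,a)=\{a\}$. Any two of these sets are nested or disjoint, and $a,b\in C(a',b')$ implies $C(a,b)\subseteq C(a',b')$. Indeed, a counterexample to either statement would be visible in a single $T_Y$ with $|Y|\leq 8$. So the Hasse diagram of these sets, with $o$ attached to the largest one, is a tree $T$ with $C_T=C$. It follows that $T|Y=T_Y$ if $o\in Y$ and $|Y|\leq 8$. The remaining cases follow by restriction.
\end{proof}

From now on let $\II\coloneqq\QQ\cap[0,1]$.

\begin{DEF}
Let $S$ be a finite non-empty set and let $\delta\in\II\setminus\{0,1\}$. A \emph{$\delta$-panel} on $S$ consists of
\begin{enumerate}[label=(\roman*)]
\item a tree $T$,
\item a \emph{label} $\lambda(w)\in\II$ with $\lambda(w)>\delta$ for every inner vertex $w$ of $T$, and
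\item two maps $\ell_0,\ell_1$ from $S$ to the leaves of $T$, such that $\ell_0(c)\neq\ell_1(c)$ for all $c\in S$ and every leaf is a value of $\ell_0$ or $\ell_1$.
\end{enumerate}
Panels on $S$ are identified if there is an isomorphism of their trees that respects $\lambda$, $\ell_0$ and $\ell_1$. A panel is restricted to a non-empty set $S'\subseteq S$ by restricting its tree to $\ell_0[S']\cup\ell_1[S']$ and keeping the labels.
\end{DEF}

A one-element set carries exactly one $\delta$-panel, whose tree is a single edge.

Let $(X,d)$ be an ultrametric space, let $p\in X$, and let $\delta\in\II\setminus\{0,1\}$. The \emph{cone} $[p]_\delta$ is the open ball $\{x\in X\mid d(p,x)<\delta\}$ together with the number $\delta$, its \emph{level}. The cones of level $\delta$ contained in one closed ball of radius $\delta$ form a \emph{family}.

\begin{DEF}
A \emph{decorated space} $\bX$ is a finite non-empty ultrametric space $(X,d)$ with distances in $\II\setminus\{1\}$, together with a $\delta$-panel on each of its families of level $\delta$, for every $\delta\in\II\setminus\{0,1\}$.
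\end{DEF}

Only finitely many families have more than one member, so this is a finite amount of information. Every non-empty $Y\subseteq X$ induces a \emph{subspace}: we identify the cones of $Y$ with the cones of $X$ that meet $Y$, and we restrict the panels. Applying an order automorphism of $\II$ to all distances, levels and labels of a decorated space gives another one, called a \emph{rescaling} of it.

Let $p_1,\dots,p_k$ be points of $\bX$, not necessarily distinct, whose diameter $\delta$ is positive. The cones $[p_j]_\delta$ belong to one family. For $i_1,\dots,i_k\in\{0,1\}$ we call $\ell_{i_1}([p_1]_\delta),\dots,\ell_{i_k}([p_k]_\delta)$ the \emph{leaves selected} by these points and indices.

\begin{LEM}\label{lem_data}
A decorated space is determined by its set of points and the following data:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the distances;
\item for $k\leq 4$, which of the selected leaves coincide and, if they are pairwise distinct, the restriction of the tree to them;
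\item for $k=3$, if the selected leaves are pairwise distinct, the label $\lambda_{i_1i_2i_3}(p_1,p_2,p_3)$ of their median.
\end{enumerate}
The data of a subspace are obtained by restriction.
\end{LEM}

\begin{proof}
Points from at least two different cones of a family of level $\delta$ have diameter $\delta$. So (b) records all coincidences between leaves of different cones. Since a cone has only two leaves, any three or four distinct leaves of a panel are selected by suitable points. Now the trees are determined by Lemma~\ref{lem_glue}, and the labels by (c). The last assertion is clear.
\end{proof}

\section{The \Fraisse\ limit of the class of echelons}\label{sec_Fraisse}

We call $d(x,y)$ and $\lambda_{ijk}(x,y,z)$ \emph{value expressions}. There are finitely many of them, up to the names of the variables, and each involves at most three points. Following the idea of \cite{Ech23}, we now forget the numbers and keep their order.

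\begin{DEF}
The \emph{echelon} of a decorated space $\bX$ is the relational structure on $X$ that has one relation for each of the following finitely many statements:
\begin{enumerate}[label=(\roman*)]
\item the possible statements about selected leaves in Lemma~\ref{lem_data}(b),
\item ``$v$ and $v'$ are defined and $v\leq v'$'', for value expressions $v$ and $v'$ in disjoint variables,
\item ``$v$ is defined and $v=1$'', for a value expression $v$.
\end{enumerate}
The class of all echelons of decorated spaces is denoted by $\calK$.
\end{DEF}

All these relations have arity at most $6$. The echelon of a subspace is the corresponding substructure of the echelon.

\begin{LEM}\label{lem_rescale}
Two decorated spaces on the same set have the same echelon if and only if one is a rescaling of the other.
\end{LEM}

\begin{proof}
``$\Leftarrow$'': This is clear from the definition.

``$\Rightarrow$'': Matching the values of corresponding expressions gives a finite partial order isomorphism of $\II$. It fixes $0=d(p,p)$, and by (iii) it can be extended by $1\mapsto 1$. Since $\II$ is a countable dense chain, it extends to an order automorphism. After rescaling the first space by this automorphism, the two spaces have the same data, so Lemma~\ref{lem_data} applies.
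\end{proof}

\begin{PROP}\label{prop_bounded}
A finite non-empty structure $\bA$ belongs to $\calK$ if all its substructures with at most nine points do.
\end{PROP}

\begin{proof}
Consider the value expressions, evaluated at tuples from $A$, that $\bA$ declares to be defined. Any three of them involve at most nine points, so $\bA$ equips them with a total preorder. The expressions $d(p,p)$ lie in its least class. The expressions declared to be $1$, if there are any, form its greatest class. Assign numbers from $\II$ to the classes in a strictly increasing way, so that the least class receives $0$ and exactly the expressions declared to be $1$ receive $1$.

By Lemmas~\ref{lem_data} and~\ref{lem_rescale}, each non-empty $Y\subseteq A$ with $|Y|\leq 9$ carries exactly one decorated space $\bX_Y$ that has the chosen values and whose echelon is the substructure of $\bA$ on $Y$. These spaces are compatible with passing to subspaces. In particular, the chosen distances form an ultrametric $d$ on $A$ with values below $1$.

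Consider a family of $(A,d)$ of level $\delta$ with at least two members. Choose a set $R$ containing one representative point from each of its cones. The spaces $\bX_{R'}$ with $R'\subseteq R$ and $|R'|\leq 9$ provide compatible $\delta$-panels. Call $(p,i),(q,j)\in R\times\{0,1\}$ equivalent if $\ell_i([p]_\delta)=\ell_j([q]_\delta)$ in these panels. This is an equivalence relation, and it never identifies $(p,0)$ with $(p,1)$. Let $L$ be its set of classes.

For $Y\subseteq L$ with $2\leq|Y|\leq 8$, pick one pair $(p,i)$ from each class in $Y$. The panel on the points picked restricts to a labelled tree $T_Y$ with leaf set $Y$. It does not depend on the pairs, since they can be exchanged one at a time within sets of nine points. Lemma~\ref{lem_glue} glues the trees $T_Y$ to a tree $T$ with leaf set $L$. If two triples of leaves have the same median in $T$, then they have the same median in $T_Y$, where $Y$ is their union. So the labels of the trees $T_Y$ define a labelling of $T$, and we obtain a $\delta$-panel on the family.

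Doing this for all families gives a decorated space $\bX$ on $A$. It remains to compare its data with those of the spaces $\bX_Y$. They agree on tuples of representatives by construction. Given at most four points of diameter $\delta>0$, let $Y$ consist of these points and the representatives of their cones of level $\delta$. Then $|Y|\leq 8$, and both in $\bX$ and in $\bX_Y$ the points select the same leaves as their representatives. So the data agree on all tuples, and $\bA$ is the echelon of $\bX$.
\end{proof}

\begin{PROP}\label{prop_AP}
The class $\calK$ has the amalgamation property.
\end{PROP}

\begin{proof}
Let $\bX_1$ and $\bX_2$ be decorated spaces whose echelons agree on the non-empty set $A=X_1\cap X_2$. By Lemma~\ref{lem_rescale} we may rescale $\bX_2$ so that both induce the same subspace on $A$. We define a decorated space on $X_1\cup X_2$ that has $\bX_1$ and $\bX_2$ as subspaces.

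For $x\in X_1$ and $y\in X_2$ put
\[
d(x,y)\coloneqq\min_{a\in A}\,\max\{d(x,a),d(a,y)\}.
\]
This agrees with the given distances if $x\in A$ or $y\in A$. For $x,x'\in X_1$ and $y\in X_2$, the inequality $d(x,y)\leq\max\{d(x,x'),d(x',y)\}$ is immediate. If $a$ and $a'$ attain the minima for $(x,y)$ and $(x',y)$, then
\[
d(x,x')\leq\max\{d(x,a),d(a,y),d(y,a'),d(a',x')\}=\max\{d(x,y),d(x',y)\}.
\]
By symmetry, $d$ is an ultrametric. By its definition, every open or closed ball that meets both $X_1$ and $X_2$ also meets $A$.

Let $S$ be a family of $X_1\cup X_2$. Denote by $S_1$, $S_2$ and $S_0$ the sets of its cones that meet $X_1$, $X_2$ and $A$, respectively. Then $S=S_1\cup S_2$ and $S_0=S_1\cap S_2$. If $S_1$ or $S_2$ is empty, then $S$ already has a panel. Otherwise $S_0\neq\emptyset$, and we have panels on $S_1$ and $S_2$ with the same restriction to $S_0$. Let $T_1$, $T_2$ and $T_0$ be the three trees.

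Each $T_i$ arises from $T_0$ by subdividing edges and then attaching branches at inner vertices of $T_0$ and at the subdividing vertices. Subdivide every edge of $T_0$ by the vertices of $T_1$ that lie on it, followed by those of $T_2$, keeping the order within each of the two groups. Then attach the branches of both trees disjointly, and keep all labels and the maps $\ell_0,\ell_1$. The result is a panel on $S$ that restricts to the given panels on $S_1$ and $S_2$.
\end{proof}

\begin{THM}\label{thm_M}
There is a countable finitely bounded homogeneous structure $\bM$ whose finite non-empty substructures are, up to isomorphism, the members of $\calK$.
\end{THM}

\begin{proof}
The class $\calK$ is hereditary and has a finite signature. It contains only one structure on one point, so Proposition~\ref{prop_AP} also gives the joint embedding property. \Fraisse's theorem provides $\bM$, and $\bM$ is finitely bounded by Proposition~\ref{prop_bounded}.
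\end{proof}

\section{Splittings and heights}\label{sec_heights}

The \emph{nodes} of a decorated space are its cones and one further symbol $\top$. We put $[p]_1\coloneqq\top$ for every point $p$. If $[p]_\delta$ and $[p']_\delta$ belong to the same family, then $[p]_\mu=[p']_\mu$ for all $\mu>\delta$. Hence each inner vertex $w$ in the panel of this family determines a node $[p]_{\lambda(w)}$, which we call the \emph{target} of $w$.

\begin{DEF}
Cones $c_1,c_2,c_3$ \emph{split} a node $t$ if they belong to one family, and its panel has distinct leaves $a_1,a_2,a_3$ such that
\[
(\ell_0(c_1),\ell_1(c_1))=(a_1,a_2),\quad (\ell_0(c_2),\ell_1(c_2))=(a_2,a_3),\quad (\ell_0(c_3),\ell_1(c_3))=(a_3,a_1),
\]
and $t$ is the target of $\med(a_1,a_2,a_3)$.
\end{DEF}

A pair of points $(p,q)$ \emph{names} the cone $[p]_{d(p,q)}$ if $p\neq q$, and it names $\top$ if $p=q$. In the latter case it is called \emph{diagonal}. For pairs $u_1,u_2,u_3,u$ we write $\Split(u_1,u_2,u_3;u)$ if $u_1,u_2,u_3$ name cones that split the node named by $u$.

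This statement depends only on the subspace formed by the at most eight points involved, and it is invariant under rescaling. By Lemma~\ref{lem_rescale} it depends only on the echelon of these points. Hence $\Split$ is a relation on $M^2$ that is defined by a quantifier-free formula in $\bM$.

\begin{LEM}\label{lem_exist}
For every $u\in M^2$ there are $u_1,u_2,u_3\in M^2$ with $\Split(u_1,u_2,u_3;u)$.
\end{LEM}

\begin{proof}
Let $u=(p,q)$, and let $\bY$ be a decorated space whose echelon is the substructure of $\bM$ on $\{p,q\}$. Put $\mu\coloneqq d(p,q)$ if $p\neq q$, and $\mu\coloneqq 1$ otherwise. Choose a rational $\delta$ with $0<\delta<\mu$.

Let $p_1\coloneqq p$, and add two points $p_2,p_3$ so that $p_1,p_2,p_3$ have mutual distance $\delta$. If $p\neq q$, give the new points distance $\mu$ from $q$, and keep the panel of $\bY$ on the family of level $\mu$. On the family formed by the cones $c_i=[p_i]_\delta$, take the star with leaves $a_1,a_2,a_3$, label its centre by $\mu$, and define $\ell_0,\ell_1$ as in the preceding definition.

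We obtain a decorated space that extends $\bY$ and satisfies $\Split((p_1,p_2),(p_2,p_3),(p_3,p_1);u)$. By homogeneity, its echelon embeds into $\bM$ over $\{p,q\}$.
\end{proof}

The next proposition is the heart of the matter. Modulo $2$, the three cones of a splitting behave like a single node one step further from $\top$.

\begin{PROP}\label{prop_height}
For every finite non-empty $X\subseteq M$ there is a function $h\colon X^2\to\NN$ that vanishes on diagonal pairs and satisfies
\begin{equation}\label{eq_height}
g(h(u_1))+g(h(u_2))+g(h(u_3))=g(h(u)+1)
\end{equation}
for every function $g\colon\NN\to\FF$ and all $u_1,u_2,u_3,u\in X^2$ with $\Split(u_1,u_2,u_3;u)$.
\end{PROP}

\begin{proof}
Let $\bX$ be a decorated space whose echelon is the substructure of $\bM$ on $X$. In the tree of each panel, subdivide one edge by a new vertex with label $1$, and attach a new leaf $o$ to this vertex. The medians of the old leaves do not change, and the new vertex has target $\top$.

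Define the \emph{parent} $\pi(c)$ of a cone $c$ to be the target of $\med(o,\ell_0(c),\ell_1(c))$, computed in the enlarged tree of the family of $c$. The parent of $c$ is either $\top$ or a cone whose level is a label greater than the level of $c$. Only finitely many labels occur, so iterating $\pi$ leads to $\top$. We may therefore define the \emph{height} of a node by $h(\top)\coloneqq 0$ and $h(c)\coloneqq h(\pi(c))+1$. The height of a pair is the height of the node it names.

Suppose that $c_1,c_2,c_3$ split $t$, with leaves $a_1,a_2,a_3$. Then $\pi(c_1),\pi(c_2),\pi(c_3),t$ are the targets of
\[
\med(o,a_1,a_2),\quad\med(o,a_2,a_3),\quad\med(o,a_3,a_1),\quad\med(a_1,a_2,a_3).
\]
By Lemma~\ref{lem_parity}, every node occurs an even number of times among them. Hence every number occurs an even number of times among $h(c_1),h(c_2),h(c_3),h(t)+1$, which gives \eqref{eq_height}.
\end{proof}

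\begin{REM}
Parents and heights depend on the positions chosen for the leaves $o$, and they are not part of the structure. A single cone determines only two leaves, and hence no median and no label. This is why iterating the parent map is compatible with a finite signature.
\end{REM}

\begin{DEF}
An \emph{$n$-tower} is a system $(u_s)$ of elements of $M^2$, indexed by the words $s$ over $\{1,2,3\}$ of length $|s|\leq n$, such that $u_\emptyset$ is diagonal and $\Split(u_{s1},u_{s2},u_{s3};u_s)$ holds whenever $|s|<n$.
\end{DEF}

\begin{COR}\label{cor_tower}
For every $n$ there exists an $n$-tower. If $h$ is as in Proposition~\ref{prop_height} and $(u_s)$ is an $n$-tower in $X^2$, then $\sum_{|s|=n}g(h(u_s))=g(n)$ for all $g\colon\NN\to\FF$.
\end{COR}

\begin{proof}
Existence follows from Lemma~\ref{lem_exist}. The identity holds for $n=0$. By \eqref{eq_height}, the sum over $|s|=n+1$ equals $\sum_{|s|=n}g(h(u_s)+1)$. By induction, applied to the function $k\mapsto g(k+1)$, this is $g(n+1)$.
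\end{proof}

\section{Definable systems of linear equations}\label{sec_linear}

A \emph{two-counter machine} has a finite set $Q$ of states, including an initial state $q_0$ and a halting state $q_h$. Every state $q\neq q_h$ carries one instruction, which refers to one of the two counters and has one of the following forms:
\begin{itemize}
\item \emph{increment}: add $1$ to the counter and go to $q'$;
\item \emph{test}: if the counter is positive, subtract $1$ and go to $q'$, and otherwise go to $q''$.
\end{itemize}
A \emph{configuration} is a triple $(q,i,j)\in Q\times\NN\times\NN$. By a theorem of Minsky \cite[Chapter~14]{Min67}, there is such a machine for which the set
\[
H\coloneqq\{n\in\NN\mid\text{the machine halts when started in }(q_0,n,0)\}
\]
is undecidable. We fix this machine for the rest of the paper.

Let $V\coloneqq Q\times M^2\times M^2$. We consider linear equations over $\FF$ in unknowns $y(v)$, where $v\in V$. A \emph{scheme} $\rho$ consists of a set $D_\rho\subseteq V^k$, a set $J_\rho\subseteq\{1,\dots,k\}$ and a constant $c_\rho\in\FF$. Here $D_\rho$ is required to be defined by prescribing the $k$ states and imposing a quantifier-free formula of $\bM$ on the remaining coordinates. The scheme stands for the equations
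\[
\sum_{j\in J_\rho}y(v_j)=c_\rho\qquad\text{for all }(v_1,\dots,v_k)\in D_\rho.
\]

\begin{DEF}
For $n\in\NN$, the system $\Sigma_n$ consists of the finitely many schemes listed below. In them, $(u_1,u_2,u_3;u)$ ranges over the relation $\Split$, the pair $z$ ranges over the diagonal pairs, and $w,w'$ range over $M^2$.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $q$ increments the first counter:
\[
y(q,u,w)+y(q',u_1,w)+y(q',u_2,w)+y(q',u_3,w)=0.
\]
\item\label{E2} If $q$ tests the first counter:
\begin{gather*}
y(q,u_1,w)+y(q,u_2,w)+y(q,u_3,w)+y(q',u,w)=0,\\
y(q,z,w)+y(q'',z,w)=0.
\end{gather*}
\item\label{E3} For instructions that refer to the second counter: the same equations, with the last two arguments of $y$ exchanged.
\item\label{E4} $y(q_h,w,w')=0$.
\item\label{E5} For every $n$-tower $(u_s)$:
\[
\sum_{|s|=n}y(q_0,u_s,u_\emptyset)=1.
\]
\end{enumerate}
In \ref{E5}, the set $D_\rho$ consists of the tuples $\bigl((q_0,u_s,u_\emptyset)\bigr)_{|s|\leq n}$, and $J_\rho$ corresponds to the words of length $n$.
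\end{DEF}

Only the last scheme depends on $n$, and it can be computed from $n$. It is also the only scheme with $c_\rho=1$.

\begin{THM}\label{thm_linear}
If $n\notin H$, then $\Sigma_n$ has a solution $y\colon V\to\FF$. If $n\in H$, then some finite set of equations of $\Sigma_n$ has no solution.
\end{THM}

\begin{proof}
Suppose that $n\notin H$. Put $G(q,i,j)\coloneqq 0$ if the machine halts when started in $(q,i,j)$, and $G(q,i,j)\coloneqq 1$ otherwise. Then $G$ has the same value at a configuration and at its successor. It vanishes in state $q_h$, and $G(q_0,n,0)=1$.

Since $\FF^V$ is compact, it suffices to solve any finite set of equations. Let $X\subseteq M$ be a finite set containing all points of the corresponding tuples from the sets $D_\rho$, and let $h$ be as in Proposition~\ref{prop_height}. For $w,w'\in X^2$ define
\[
y(q,w,w')\coloneqq G(q,h(w),h(w')).
\]
Write $i=h(u)$ and $j=h(w)$. By \eqref{eq_height} and $h(z)=0$, the three equations in \ref{E1} and \ref{E2} become
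\[
G(q,i,j)=G(q',i+1,j),\qquad G(q,i+1,j)=G(q',i,j),\qquad G(q,0,j)=G(q'',0,j).
\]
Each of them compares a configuration with its successor, so it holds. The equations \ref{E3} are treated in the same way, and \ref{E4} is clear. By Corollary~\ref{cor_tower}, the left-hand side of \ref{E5} equals $G(q_0,n,0)=1$.

Now suppose that $n\in H$. Let $m$ be greater than all counter values in the run from $(q_0,n,0)$, and fix an $m$-tower $(u_s)$. Assume that $y$ satisfies the finitely many equations of $\Sigma_n$ that involve only pairs from this tower. For $i,j\leq m$ put
\[
Y(q,i,j)\coloneqq\sum_{|s|=i}\ \sum_{|t|=j}y(q,u_s,u_t).
\]
Let $i<m$, and sum the equations \ref{E1} for the splittings $(u_{s1},u_{s2},u_{s3};u_s)$ with $|s|=i$ and the pairs $w=u_t$ with $|t|=j$. This gives $Y(q,i,j)=Y(q',i+1,j)$. In the same way, \ref{E2} gives $Y(q,i+1,j)=Y(q',i,j)$ and, with $z=u_\emptyset$, also $Y(q,0,j)=Y(q'',0,j)$. The equations \ref{E3} give the corresponding identities for the second counter. Hence $Y$ is constant along the run. But its first value is $1$ by \ref{E5}, and its last value is $0$ by \ref{E4}. This is a contradiction.
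\end{proof}

\section{Tractability and definability}\label{sec_main}

We pass from $\bM$ to a structure whose elements represent the unknowns. Let $\ast$ be a new state, and put $V^+\coloneqq(Q\cup\{\ast\})\times M^2\times M^2$. The domain of $\bG$ is
\[
\Gamma\coloneqq V^+\times\FF\times\{0,1,2\}.
\]
An element $\gamma=(v(\gamma),\epsilon(\gamma),\kappa(\gamma))$ thus has four \emph{coordinates} in $M$ and a \emph{tag}, which consists of its state, its bit $\epsilon(\gamma)$ and its colour $\kappa(\gamma)$.

The structure $\bG$ has a unary relation for each of the finitely many tags. Further, let $R$ be a $k$-ary relation of $\bM$ or equality, and let $i_1,\dots,i_k\in\{1,2,3,4\}$. Then $\bG$ has a relation that holds for $(\gamma_1,\dots,\gamma_k)$ if $R$ holds for the tuple whose $j$th entry is the $i_j$th coordinate of $\gamma_j$.

\begin{LEM}\label{lem_Gamma}
The structure $\bG$ is homogeneous and finitely bounded.
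\end{LEM}

\begin{proof}
An isomorphism between finite substructures of $\bG$ preserves tags and equalities of coordinates. So it induces an isomorphism between two finite substructures of $\bM$. This extends to an automorphism of $\bM$, which acts on $\bG$ coordinatewise and extends the given isomorphism.

Let $\bA$ be a finite structure all of whose substructures with at most nine elements embed into $\bG$. Every element of $\bA$ has exactly one tag. The relations that come from equality define an equivalence relation on $A\times\{1,2,3,4\}$. The other relations are compatible with it, because they have arity at most $6$ and their arguments can be exchanged one at a time. The quotient is therefore a structure in the signature of $\bM$, and its substructures with at most nine points lie in $\calK$. By Proposition~\ref{prop_bounded} it embeds into $\bM$. Together with the tags, this gives a map $A\to\Gamma$ that preserves and reflects all relations. It is injective, because distinct elements of $A$ differ in their tags or in one of their coordinates.
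\end{proof}

\begin{THM}\label{thm_csp}
From $n\in\NN$ one can compute a reduct $\bB_n$ of $\bG$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $n\notin H$, then $\bB_n$ is homomorphically equivalent to a structure on $\FF$ whose relations are affine subspaces. In this case $\CSP(\bB_n)$ is in \textup{P}, and $\bB_n$ does not pp-construct $K_3$.
\item If $n\in H$, then $\bB_n$ pp-constructs $K_3$, and $\CSP(\bB_n)$ is \textup{NP}-complete.
\end{enumerate}
\end{THM}

\begin{proof}
Let $\Gamma_\ast$ be the set of elements with state $\ast$, and let $\Gamma_Q\coloneqq\Gamma\setminus\Gamma_\ast$. For each scheme $\rho$ of $\Sigma_n$, with $D_\rho\subseteq V^k$, the structure $\bB_n$ has the relation
\[
R_\rho\coloneqq\bigl\{\bar\gamma\in\Gamma_Q^k\bigm|(v(\gamma_1),\dots,v(\gamma_k))\in D_\rho\bigr\}\ \cup\ \Bigl\{\bar\gamma\in\Gamma_\ast^k\Bigm|\sum_{j\in J_\rho}\epsilon(\gamma_j)=c_\rho\Bigr\}.
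\]
In addition, it has the binary relation
\[
E\coloneqq\{(\gamma,\gamma')\in\Gamma_Q^2\mid\kappa(\gamma)\neq\kappa(\gamma')\}\ \cup\ \Gamma_\ast^2.
\]
Quantifier-free definitions of these relations in $\bG$ can be computed from $n$.

\textbf{About (i):} Let $\bS_n$ be the structure on $\FF$ in which $R_\rho$ is the solution set of $\sum_{j\in J_\rho}x_j=c_\rho$ and $E$ is the full binary relation. Sending each bit to an element of $\Gamma_\ast$ with this bit is a homomorphism $\bS_n\to\bB_n$. By Theorem~\ref{thm_linear}, the system $\Sigma_n$ has a solution $y$. The map that sends $\gamma\in\Gamma_Q$ to $y(v(\gamma))$ and $\gamma\in\Gamma_\ast$ to $\epsilon(\gamma)$ is a homomorphism $\bB_n\to\bS_n$. So $\CSP(\bB_n)=\CSP(\bS_n)$, and this problem is solved by Gaussian elimination.

The operation $f(x_1,x_2,x_3)=x_1+x_2+x_3$ is a polymorphism of $\bS_n$, and it satisfies
\[
f(x,x,x')=f(x,x',x)=f(x',x,x)=f(x',x',x').
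\]
The existence of such a polymorphism passes to homomorphically equivalent structures and to graphs that are pp-definable on a power. Every polymorphism of $K_3$ depends on exactly one argument (see \cite{Bod21}), so $K_3$ has no such polymorphism. Hence $\bB_n$ does not pp-construct $K_3$.

\textbf{About (ii):} By Theorem~\ref{thm_linear} there is a finite set $F$ of equations of $\Sigma_n$ without a solution. We regard its members as pairs $(\rho,\bar v)$ with $\bar v\in D_\rho$. Let $W\subseteq V$ be the finite set of entries of these tuples. Consider the pp-formula
\[
\theta(x)\coloneqq\exists(x_v)_{v\in W}\ \Bigl(\bigwedge_{(\rho,\bar v)\in F}R_\rho(x_{v_1},\dots,x_{v_k})\ \wedge\ \bigwedge_{v\in W}E(x,x_v)\Bigr).
\]
Every $\gamma\in\Gamma_Q$ satisfies $\theta$, as witnessed by $x_v=(v,0,\kappa')$ with $\kappa'\neq\kappa(\gamma)$. If some $\gamma\in\Gamma_\ast$ satisfied $\theta$, then all witnesses would lie in $\Gamma_\ast$, and their bits would solve $F$. Hence $\theta$ defines $\Gamma_Q$.

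The pp-formula $\theta(x)\wedge E(x,x')$ now defines a complete tripartite graph on $\Gamma_Q$, together with isolated vertices. This graph is homomorphically equivalent to $K_3$. So $\CSP(\bB_n)$ is NP-hard, and it is in NP by Lemma~\ref{lem_Gamma}.
\end{proof}

\begin{COR}
It is undecidable whether a given reduct of $\bG$ pp-constructs $K_3$. If $\mathrm{P}\neq\mathrm{NP}$, then it is also undecidable whether the CSP of a given reduct of $\bG$ is in \textup{P}, and whether it is \textup{NP}-complete. \qed
\end{COR}

We turn to definability. Here the relation to be defined can be kept fixed: let
\[
U\coloneqq\{\gamma\in\Gamma_\ast\mid\epsilon(\gamma)=0\}.
\]

\begin{THM}\label{thm_def}
From $n\in\NN$ one can compute a reduct $\bC_n$ of $\bG$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $n\notin H$, then $U$ is not first-order definable in $\bC_n$.
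\item If $n\in H$, then $U$ is pp-definable in $\bC_n$.
\end{enumerate}
\end{THM}

\begin{proof}
For each scheme $\rho$ of $\Sigma_n$, with $D_\rho\subseteq V^k$, the structure $\bC_n$ has the $(k+1)$-ary relation
\[
P_\rho\coloneqq\Bigl\{(\gamma_0,\bar\gamma)\in\Gamma_\ast\times\Gamma_Q^k\Bigm|(v(\gamma_1),\dots,v(\gamma_k))\in D_\rho\ \text{ and }\sum_{j\in J_\rho}\epsilon(\gamma_j)=c_\rho\cdot\epsilon(\gamma_0)\Bigr\}.
\]
Again, quantifier-free definitions can be computed from $n$.

\textbf{About (i):} Let $y$ be a solution of $\Sigma_n$, and extend it to $V^+$ by giving it the value $1$ on all triples with state $\ast$. The map
\[
(v,\epsilon,\kappa)\mapsto(v,\epsilon+y(v),\kappa)
\]
is an involution of $\Gamma$. It adds $c_\rho$ to both sides of the equation in the definition of $P_\rho$, so it is an automorphism of $\bC_n$. It does not preserve $U$. Hence $U$ is not first-order definable in $\bC_n$.

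\textbf{About (ii):} Let $F$ and $W$ be as in the proof of Theorem~\ref{thm_csp}, and consider
\[
\psi(x)\coloneqq\exists(x_v)_{v\in W}\bigwedge_{(\rho,\bar v)\in F}P_\rho(x,x_{v_1},\dots,x_{v_k}).
\]
Every $\gamma\in U$ satisfies $\psi$, as witnessed by $x_v=(v,0,0)$. Conversely, let $\gamma$ satisfy $\psi$. Since $F$ is non-empty, we have $\gamma\in\Gamma_\ast$. If $\epsilon(\gamma)$ were $1$, then the bits of the witnesses would solve $F$. Hence $\gamma\in U$, and $\psi$ defines $U$.
\end{proof}

\begin{COR}
Given quantifier-free formulas that define relations $R_0,\dots,R_k$ in $\bG$, it is undecidable whether $R_0$ has a primitive positive definition from $R_1,\dots,R_k$. The same holds for existential positive, existential and first-order definitions. \qed
\end{COR}

\begin{REM}
The arities of the relations of $\bB_n$ and $\bC_n$ grow with $n$. This is unavoidable for a fixed structure $\bG$, which has only finitely many definable relations of each arity.
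\end{REM}

\begin{REM}
Theorem~\ref{thm_csp} does not refute the Bodirsky--Pinsker conjecture, since every $\bB_n$ behaves as the conjecture predicts. It shows that no criterion for the border can be decided throughout the scope of the conjecture. Two restricted questions are not answered by our arguments. The first is whether the border is decidable for inputs that are promised to be model-complete cores. The second is the question of \cite{BPT13} on first-order definability when the underlying structure does have the Ramsey property.
\end{REM}

\begin{thebibliography}{99}

\bibitem{BD86}
H.-J. Bandelt and A.~Dress.
\newblock Reconstructing the shape of a tree from observed dissimilarity data.
\newblock {\em Adv. in Appl. Math.}, 7(3):309--343, 1986.

\bibitem{BPR23}
A.~Barsukov, M.~Pinsker, and J.~Rydval.
\newblock Containment and FO-rewritability for guarded monotone strict NP.
\newblock arXiv:2310.01254.

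\bibitem{BKOPP19}
L.~Barto, M.~Kompatscher, M.~Ol\v{s}\'ak, T.~Van~Pham, and M.~Pinsker.
\newblock Equations in oligomorphic clones and the constraint satisfaction problem for $\omega$-categorical structures.
\newblock {\em J. Math. Log.}, 19(2):1950010, 2019.

\bibitem{BOP18}
L.~Barto, J.~Opr\v{s}al, and M.~Pinsker.
\newblock The wonderland of reflections.
\newblock {\em Israel J. Math.}, 223(1):363--398, 2018.

\bibitem{BKKM26}
A.~Barto\v{s}, W.~Kubi\'s, A.~Kwiatkowska, and M.~Malicki.
\newblock Universal homogeneous two-sorted ultrametric spaces.
\newblock arXiv:2605.13608.

\bibitem{BM06}
M.~Bhattacharjee and D.~Macpherson.
\newblock Jordan groups and limits of betweenness relations.
\newblock {\em J. Group Theory}, 9(1):59--94, 2006.

\bibitem{Bod21}
M.~Bodirsky.
\newblock {\em Complexity of infinite-domain constraint satisfaction}, volume~52 of {\em Lecture Notes in Logic}.
\newblock Cambridge University Press, Cambridge, 2021.

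\bibitem{BPP21}
M.~Bodirsky, M.~Pinsker, and A.~Pongr\'acz.
\newblock Projective clone homomorphisms.
\newblock {\em J. Symb. Log.}, 86(1):148--161, 2021.

\bibitem{BPT13}
M.~Bodirsky, M.~Pinsker, and T.~Tsankov.
\newblock Decidability of definability.
\newblock {\em J. Symb. Log.}, 78(4):1036--1054, 2013.

\bibitem{Bul17}
A.~A. Bulatov.
\newblock A dichotomy theorem for nonuniform CSPs.
\newblock In {\em Proceedings of FOCS 2017}, pages 319--330. IEEE, 2017.

\bibitem{EMI97}
D.~M. Evans, D.~Macpherson, and A.~A. Ivanov.
\newblock Finite covers.
\newblock In {\em Model theory of groups and automorphism groups}, volume 244 of {\em London Mathematical Society Lecture Note Series}. Cambridge University Press, Cambridge, 1997.

\bibitem{FP26}
R.~Feller and M.~Pinsker.
\newblock Decidability of interpretability.
\newblock arXiv:2602.02302.

\bibitem{Ech23}
M.~Gheysens, B.~Pavlica, Ch.~Pech, M.~Pech, and F.~M. Schneider.
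\newblock Echeloned spaces.
\newblock arXiv preprint, December 2023.

\bibitem{GHL22}
A.~Ghosh, P.~Hofman, and S.~Lasota.
\newblock Solvability of orbit-finite systems of linear equations.
\newblock In {\em Proceedings of LICS 2022}. ACM, 2022.

\bibitem{Hod93}
W.~Hodges.
\newblock {\em Model theory}.
\newblock Cambridge University Press, Cambridge, 1993.

\bibitem{KKOT15}
B.~Klin, E.~Kopczy\'nski, J.~Ochremiak, and S.~Toru\'nczyk.
\newblock Locally finite constraint satisfaction problems.
\newblock In {\em Proceedings of LICS 2015}, pages 475--486. IEEE, 2015.

\bibitem{Min67}
M.~L. Minsky.
\newblock {\em Computation: finite and infinite machines}.
\newblock Prentice-Hall, Englewood Cliffs, NJ, 1967.

\bibitem{MS04}
N.~Monod and Y.~Shalom.
\newblock Cocycle superrigidity and bounded cohomology for negatively curved spaces.
\newblock {\em J. Differential Geom.}, 67(3):395--455, 2004.

\bibitem{Ryd}
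J.~Rydval.
\newblock Finitely bounded homogeneity turned inside-out.
\newblock arXiv:2108.00452.

\bibitem{Sig10}
M.~H. Siggers.
\newblock A strong Mal'cev condition for locally finite varieties omitting the unary type.
\newblock {\em Algebra Universalis}, 64:15--20, 2010.

\bibitem{Zhu20}
D.~Zhuk.
\newblock A proof of the CSP dichotomy conjecture.
\newblock {\em J. ACM}, 67(5):30:1--30:78, 2020.

\end{thebibliography}
\end{document}
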